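\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\theoremstyle{plain}
\newtheorem{thm}[rem]{Theorem}
\newtheorem{prop}[rem]{Proposition}
\newtheorem{lemma}[rem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\allowdisplaybreaks

\title{Global regularity for planar dense gases with constant heat conductivity
and large initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsubsection*{Abstract}
{\small
We study the compressible Navier--Stokes--Fourier system on the two-dimensional torus,
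with \emph{constant} heat conductivity, constant shear viscosity and a density-dependent
bulk viscosity. This problem is critical with respect to the energy, and the conservation
laws do not bound the viscous dissipation.

We prove that all smooth data without vacuum generate global smooth solutions, with no
assumption of smallness or symmetry. The bulk viscosity is required to diverge at a maximal
density, or else to grow faster than a double exponential. Ideal gases and van der Waals
gases are both covered. The proof combines a scale-invariant monotonicity formula for the
temperature with a parabolic estimate whose loss is linear in the number of dyadic blocks
involved.

For an ideal gas whose bulk viscosity behaves like $(\rho^*-\rho)^{-\sigma}$, the result is
sharp: all smooth solutions are global if and only if $\sigma\geq1$.
}

\medbreak
\noindent\textbf{Keywords.}
{\small Navier--Stokes--Fourier system; large data; global regularity;
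Vaigant--Kazhikhov model; van der Waals gas; parabolic regularity.}

\medbreak
\noindent\textbf{Mathematics Subject Classification (2020).}
{\small Primary: 35Q35. Secondary: 76N10, 35B65.}

\section{Introduction}

The subject of this paper is the \emph{Navier--Stokes--Fourier system} for a planar gas:
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\partial_t\rho+\div(\rho u)=0,\\
&\rho(\partial_tu+u\cdot\nabla u)+\nabla P
   =\div(2\mu\,\mathbb{D}u)+\nabla\bigl(\lambda(\rho)\div u\bigr),\\
&\rho(\partial_t\theta+u\cdot\nabla\theta)+\theta\,p(\rho)\div u
   =\kappa\Delta\theta+Q .
\end{aligned}\right.
\end{equation}
The unknowns are the density $\rho>0$, the velocity $u\in\R^2$ and the temperature
$\theta>0$, which are functions of $t\geq0$ and $x\in\T^2=\R^2/\mathbb{Z}^2$. The pressure
and the viscous heating are
$$
P=\theta\,p(\rho)+p_e(\rho),\qquad Q=2\mu|\mathbb{D}u|^2+\lambda(\rho)(\div u)^2,
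$$
where $\mathbb{D}u$ is the symmetric part of $\nabla u$. The shear viscosity $\mu$ and the
heat conductivity $\kappa$ are positive constants, and $\lambda\geq0$ will be called the
bulk viscosity. The unit of temperature is chosen so that the specific heat equals $1$.

\medbreak
If the pressure depends on the density alone, the first two equations decouple and form the
barotropic Navier--Stokes system. For this system, Vaigant and Kazhikhov \cite{VK} discovered
that the law $\lambda=\rho^\beta$, $\beta>3$, yields global smooth solutions in dimension two
for data of any size. Huang and Li \cite{HL} lowered the exponent to $\beta>4/3$. Recently,
Fan, Jiang, Li and L\"u reached $\beta>1$ and treated more general laws \cite{FJLL1,FJLL2}.
The case $\beta=1$ was then settled by Li, Liang and Ye \cite{LLY} and by Fan, Huang and
Lei \cite{FHL}. In this theory one starts from the energy inequality, which gives
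$\nabla u\in L^2_t(L^2)$.

\medbreak
For the full system this bound is missing, because the dissipated energy becomes heat, and
heat can do work again. With constant coefficients, smooth solutions are global in dimension
one, by the theorem of Kazhikhov and Shelukhin \cite{KS}, and near equilibrium \cite{MN}. For
large data in higher dimension there are continuation criteria, see e.g.\ \cite{SWZ,Wang,WZ}.
The results closest to ours are due to Lei and Song \cite{LS1,LS2}, who extended the
Vaigant--Kazhikhov theory to heat-conducting planar flows with a \emph{degenerate},
temperature-dependent conductivity.

It is natural to ask whether such a theory exists for Fourier's law with constant $\kappa$,
as in \cite{KS}. To our knowledge, global regularity for arbitrary smooth planar data has not
been proved in this case for any choice of $\lambda(\rho)$. Here we prove it for bulk
viscosities which diverge at a maximal density $\rho^*$, and we find the exact rate of
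divergence which is needed for an ideal gas. Viscosities of this kind model dense and
congested media, see e.g.\ \cite{BNP}. We also treat laws with no maximal density, provided
they grow faster than a double exponential. We do \emph{not} reach the power laws
$\lambda=\rho^\beta$, for which the case of constant $\kappa$ remains open.

\medbreak
Let us introduce the unknowns we shall work with. Write
$\dot f=\partial_tf+u\cdot\nabla f$ and $\nabla^\perp=(-\partial_2,\partial_1)$, and set
\begin{equation}\label{unknowns}
\nu=2\mu+\lambda(\rho),\qquad d=\div u,\qquad
\omega=\curl u=\partial_1u_2-\partial_2u_1,\qquad G=\nu d-P.
\end{equation}
The function $G$ is the effective viscous flux. If $\Theta$ denotes a primitive of
$\nu(\rho)/\rho$, System \eqref{NSF} becomes
\begin{equation}\label{system}
\left\{\begin{aligned}
&(\partial_t+u\cdot\nabla)\Theta(\rho)=-G-P,\\
&\rho\dot u=\nabla G+\mu\nabla^\perp\omega,\\
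&\rho\dot\theta-\kappa\Delta\theta=F,\qquad F:=Q-\theta p\,d .
\end{aligned}\right.
\end{equation}

A related argument appears in the analysis by Fanelli and Liao \cite{FL} of the inviscid zero-Mach
number system, another heat-conducting model with a non-solenoidal velocity. They control the
divergence through the parabolic smoothing of the quantity which determines it. Then,
following Vishik \cite{V} and Hmidi and Keraani \cite{HK}, they cut a dyadic decomposition at
a free level $N$. About $N$ blocks are bounded in a weak norm, and the others in a strong
norm which may be exponentially large. The outcome is an estimate which is only
\emph{linear} in $N$.

Our estimates have a similar structure. Here the divergence is
determined by $\rho$ and by the parabolic quantities $G$ and $\theta$. Cutting these at a
suitable level gives a smoothing estimate with a loss linear in $N$, and with constants
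independent of the size of $\lambda$ (Proposition \ref{p:parabolic}). In the $H^1$ setting,
the cutting inequality is the one of Brezis, Gallouet and Wainger \cite{BG,BW}. The
underlying energy method on material derivatives is due to Hoff \cite{H1,H2}, and its
combination with logarithmic inequalities goes back to Desjardins \cite{De}; see also
\cite{HL,SWZ}.

The new ingredient is a substitute for the missing dissipation bound. For each time $t_*$,
we find a scale-invariant nonnegative quantity whose integral over $[0,t_*]$ is bounded by
the energy (Proposition \ref{p:mono}). If the solution is very large at time $t_*$, then the
time interval at distance $2^{-j}$ from $t_*$ contributes at least a multiple of $1/j$ to
this integral. The harmonic series diverges, so this can happen only for a bounded number of
indices $j$. It is here that the linear dependence on $N$ is essential: a loss $N^{1+\eps}$
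would give nothing. Counting scales against a critical bound is an idea familiar from the
work of Tao \cite{Tao} on incompressible flows.

\bigbreak
The paper is organized as follows. Section \ref{s:results} contains the assumptions and the
statements. Section \ref{s:tools} collects the tools we need. The a priori estimates are
established in Section \ref{s:estimates}, and the theorems are proved in
Section \ref{s:proofs}.

\section{Main results}\label{s:results}

Fix $\rho^*\in\,]0,+\infty]$. The functions $\lambda\geq0$, $p\geq0$ and $p_e$ are always
continuous on $[0,\rho^*[$ and smooth on $]0,\rho^*[$. We call an initial datum
\emph{admissible} if
$$
(\rho_0,u_0,\theta_0)\in C^\infty(\T^2),\qquad 0<\rho_0<\rho^*,\qquad\theta_0>0 .
$$
A \emph{smooth solution} is a $C^\infty$ solution with $0<\rho<\rho^*$ and $\theta>0$.

Our structural assumption is that, for some $K\geq1$ and all $\rho\in\,]0,\rho^*[$,
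\begin{equation}\label{H}
p^2\leq K\rho\nu,\qquad p\leq K\nu,\qquad
\rho\Bigl|\Bigl(\frac1\nu\Bigr)'\Bigr|+\rho\Bigl|\Bigl(\frac p\nu\Bigr)'\Bigr|\leq K,
\qquad |p_e|+\rho|p_e'|\leq K .
\end{equation}
It puts no upper bound on $\nu$, nor on $p$ when $\nu$ is unbounded, and it does not require
the pressure to be monotone.

Let us see what the conservation laws provide. Set
$$
M=\int\rho_0,\qquad E=\int\rho_0\Bigl(\frac{|u_0|^2}2+\theta_0\Bigr),\qquad
\Pi(\rho)=\rho\int_M^\rho\frac{p_e(r)}{r^2}\dd r .
$$
The integrals of $\rho$ and of $\rho(|u|^2/2+\theta)+\Pi(\rho)$ are conserved. Since
$|\Pi(\rho)|\leq K(1+\rho/M)$, we get
\begin{equation}\label{energy}
\int\rho=M,\qquad\int\rho\Bigl(\frac{|u|^2}2+\theta\Bigr)\leq E+4K .
\end{equation}
When $p_e=0$, both the system on $\R^2$ and its energy are invariant under
$(\rho,u,\theta)\mapsto(\rho,\ell u,\ell^2\theta)(\ell^2t,\ell x)$. Thus \eqref{energy} is a
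critical bound, and it comes with no dissipation term. A conductivity growing like a power of
$\theta$ would break this invariance in favour of diffusion.

In order to bound the density by means of the first equation of \eqref{system}, we ask that
$\Theta(\rho)\to+\infty$ as $\rho\to\rho^*$, and more precisely that
\begin{equation}\label{growth}
\lim_{\rho\to\rho^*}\frac{\log\log\Theta(\rho)}{\rho}=+\infty .
\end{equation}
For $\rho^*<+\infty$ this just means that $\lambda$ is not integrable near $\rho^*$.

\begin{thm}\label{t:global}
Let $\mu,\kappa>0$ be arbitrary constants, and assume \eqref{H} and \eqref{growth}. Then, for
every admissible initial datum, System \eqref{NSF} has a unique smooth solution on
$[0,+\infty[\,\times\T^2$.

If $\rho^*<+\infty$, one has in addition
\begin{equation}\label{universal}
\|\nabla u(t)\|_{L^2}+\|(G,\omega,\theta)(t)\|_{H^1}\leq(e+1/t)^{C}
\qquad\text{for all }t>0,
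\end{equation}
where $C$ depends on the datum only through $M$ and $E$.
\end{thm}

\begin{rem}\label{r:examples}
Let $\mathsf a,\mathsf b,\mathsf r,\lambda_0$ be positive constants, let
$\rho^*=1/\mathsf b$ and
\begin{equation}\label{law}
\lambda(\rho)=\frac{\lambda_0\,\rho^2}{(1-\mathsf b\rho)^{\sigma}} .
\end{equation}
A direct computation shows that the theorem applies to the ideal gas $P=\mathsf r\rho\theta$
when $\sigma\geq1$, and to the van der Waals gas
$$
P=\frac{\mathsf r\rho\theta}{1-\mathsf b\rho}-\mathsf a\rho^2
$$
when $\sigma\geq2$. In the second case the data may lie in the region where
$\partial_\rho P<0$. No relation between the parameters and the data is required.

With $\rho^*=+\infty$, the theorem applies for instance to the ideal gas with
$\lambda=\exp(\exp\rho^2)$.
\end{rem}

For an ideal gas with a maximal density, condition \eqref{growth} cannot be weakened.

\begin{thm}\label{t:sharp}
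Let $\rho^*<+\infty$ and $P=\mathsf r\rho\theta$, and suppose that $\lambda$ is integrable on
$]0,\rho^*[$. Then, for all small enough $\delta>0$, the smooth solution with initial datum
$$
\rho_0=(1-\delta)\rho^*,\qquad u_0=(\sin2\pi x_1,0),\qquad\theta_0=1
$$
has lifespan at most $2\delta$.
\end{thm}

\begin{rem}
Hence, for the ideal gas with the law \eqref{law}, all admissible data generate global smooth
solutions if and only if $\sigma\geq1$. We make no claim of optimality when $\rho^*=+\infty$.
In that case the double exponential in \eqref{growth} is the one which appears in
estimate \eqref{global-bound} below.
\end{rem}

We end this section with some notation. Integrals with no specified domain are over $\T^2$.
We write $\|\cdot\|_r$ for the norm of $L^r(\T^2)$ and $\bar f$ for the mean of $f$. Unless
stated otherwise, $C$ and $c$ are positive constants depending only on $\mu$, $\kappa$, the
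constitutive functions, $M$ and $E$. We shall often use the identities
$$
\ddt\int f=\int(\dot f+df),\qquad\ddt\int\rho f=\int\rho\dot f .
$$

\section{Some tools from Fourier analysis}\label{s:tools}

We use the periodic Littlewood--Paley decomposition $f=\bar f+\sum_{j\geq0}\Delta_jf$, where
$\Delta_j$ is a smooth cut-off to frequencies of size $2^j$ (see \cite{BCD}, Chapter 2), and
we put $\|f\|_{B^0_{\infty,1}}=|\bar f|+\sum_j\|\Delta_jf\|_\infty$. In dimension two,
Bernstein's inequalities give
$$
\|\Delta_jf\|_\infty\leq
C\min\bigl\{\|f\|_\infty,\ \|\nabla\Delta_jf\|_2,\ 2^{-j/2}\|\nabla f\|_4\bigr\}.
$$

\begin{lemma}\label{l:cut}
For all smooth $f$, $g$ and every integer $N\geq1$,
\begin{align}
\|f\|_\infty&\leq|\bar f|+C\sqrt N\,\|\nabla f\|_2+C2^{-N/2}\|\nabla f\|_4,\label{cut1}\\
\Bigl|\int fg\Bigr|&\leq\bigl(|\bar f|+C\sqrt N\,\|\nabla f\|_2\bigr)\|g\|_1
   +C2^{-N}\|\nabla f\|_2\|g\|_2,\label{cut2}\\
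\|f\|_{B^0_{\infty,1}}&\leq CN\|f\|_\infty+C2^{-N/2}\|\nabla f\|_4 .\label{cut3}
\end{align}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality and almost orthogonality,
$$
\sum_{j<N}\|\Delta_jf\|_\infty\leq C\min\bigl\{\sqrt N\|\nabla f\|_2,\ N\|f\|_\infty\bigr\}.
$$
For the remaining blocks, we have
$\sum_{j\geq N}\|\Delta_jf\|_\infty\leq C2^{-N/2}\|\nabla f\|_4$ and
$\sum_{j\geq N}\|\Delta_jf\|_2\leq C2^{-N}\|\nabla f\|_2$.
\end{proof}

Mean values will be handled by the next lemma, which needs neither a lower bound for $\rho$
nor an upper bound for $\nu$.

\begin{lemma}\label{l:mean}
Suppose that $0<\rho<\rho^*$, $\rho\leq R$ and $\int\rho=M$. Then
$$
|\bar f|\leq C\Bigl|\int\rho f\Bigr|+C\sqrt R\,\|\nabla f\|_2,\qquad
|\bar f|\leq C\bigl\|f/\sqrt{\nu(\rho)}\bigr\|_2+C\|\nabla f\|_2 .
$$
\end{lemma}

\begin{proof}
For the first inequality, write $M\bar f=\int\rho f-\int\rho(f-\bar f)$, and use
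$\|\rho\|_2^2\leq RM$ and Poincar\'e's inequality. For the second one, fix
$M'\in\,]M,\rho^*[$. The set $\Omega=\{\rho\leq M'\}$ has measure at least $1-M/M'$, and
$\nu\leq C$ on it. We conclude by
$|\Omega|^{1/2}|\bar f|\leq\|f\|_{L^2(\Omega)}+\|f-\bar f\|_2$.
\end{proof}

Let us also recall the div-curl estimates
\begin{equation}\label{divcurl}
\|\nabla v\|_r\leq C\|(\div v,\curl v)\|_r\quad(r=2,4),\qquad
\|\nabla v\|_\infty\leq C\|(\div v,\curl v)\|_{B^0_{\infty,1}} .
\end{equation}
By the $L^r$ boundedness of the Helmholtz projections, the momentum equation in
\eqref{system} implies
\begin{equation}\label{elliptic}
\|\nabla G\|_r+\|\nabla\omega\|_r\leq C\|\rho\dot u\|_r\qquad(r=2,4).
\end{equation}
For $|\alpha|\leq m$ and $(r_1,r_2),(r_3,r_4)\in\{(\infty,2),(4,4)\}$, the
Gagliardo--Nirenberg inequalities give the usual product and commutator bounds
\begin{equation}\label{moser}
\begin{aligned}
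\|fg\|_{H^m}&\leq C\bigl(\|f\|_{r_1}\|g\|_{W^{m,r_2}}+\|g\|_{r_3}\|f\|_{W^{m,r_4}}\bigr),\\
\|[\partial^\alpha,f]g\|_2&\leq
C\bigl(\|\nabla f\|_{r_1}\|g\|_{W^{m-1,r_2}}+\|g\|_{r_3}\|f\|_{W^{m,r_4}}\bigr).
\end{aligned}
\end{equation}

Finally, \eqref{NSF} is a transport equation coupled with a strongly parabolic system. The
classical local theory for such systems \cite{VH,Ka}, whose proofs are the same on the torus,
gives the following statement.

\begin{prop}\label{p:local}
Every admissible datum generates a unique smooth solution on a maximal interval $[0,T^*[$.
If $T^*<+\infty$, then either $(\rho,\theta)$ does not stay in a compact subset of
$]0,\rho^*[\,\times\,]0,+\infty[$, or some $H^k$ norm of $(\rho,u,\theta)$ is unbounded on
$[0,T^*[$.
\end{prop}

\section{A priori estimates for the temperature and the effective flux}\label{s:estimates}

Throughout this section we assume \eqref{H}. We consider a smooth solution on $[0,T]$, and a
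number $R\geq3$ such that $\rho\leq R$ on $[0,T]\times\T^2$. The constants $C$ and $c$ do not
depend on $T$ or $R$.

The first subsection deals with the temperature alone, and the second one with the parabolic
estimate. The two are combined in the third subsection.

\subsection{A monotonicity formula for the temperature}

Since $2|\mathbb{D}u|^2\geq d^2$, we have $Q\geq\nu d^2/2$. Hence, by \eqref{H},
$$
\theta p|d|\leq\frac{\nu d^2}4+\frac{\theta^2p^2}\nu\leq\frac Q2+K\rho\theta^2,
$$
and the temperature satisfies
\begin{equation}\label{super}
\rho\dot\theta-\kappa\Delta\theta\geq\frac Q2-K\rho\theta^2 .
\end{equation}
As in the theory of weak solutions \cite{Fe}, we renormalize this inequality. For any smooth
$h=h(t,\theta)$ with $h_\theta\geq0$,
\begin{equation}\label{renorm}
\ddt\int\rho h\geq
\int\Bigl(\rho\,(h_t-K\theta^2h_\theta)+\frac Q2h_\theta
-\kappa h_{\theta\theta}|\nabla\theta|^2\Bigr).
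\end{equation}
The point is to let $h$ depend on time in such a way that $h_t$ dominates the absorption
term.

\begin{prop}\label{p:mono}
For $t_*\in\,]0,T]$ and $t\leq t_*$, define
$$
m(t)=\int\left(\frac{Q+\rho\theta^2}{(1+(t_*-t)\theta)^2}
+\frac{(t_*-t)\,|\nabla\theta|^2}{(1+(t_*-t)\theta)^3}\right).
$$
Then
\begin{equation}\label{mono}
\int_0^{t_*}m(t)\dd t\leq C .
\end{equation}
Moreover, for every interval $I\subset[0,T]$ of length $s$,
\begin{equation}\label{entropy}
\int_I\Bigl(\|\nabla\log(1+s\theta)\|_2^2
+s\int\frac{Q+\rho\theta^2}{1+s\theta}\Bigr)\dd t\leq Cs .
\end{equation}
\end{prop}

\begin{proof}
Take $h=\theta/(1+\tau\theta)$ with $\tau=2K(t_*-t)$. Then
$$
h_\theta=\frac1{(1+\tau\theta)^2},\qquad
h_{\theta\theta}=-\frac{2\tau}{(1+\tau\theta)^3},\qquad h_t=2K\theta^2h_\theta .
$$
So the right-hand side of \eqref{renorm} is at least $c\,m(t)$. As $0\leq h\leq\theta$,
estimate \eqref{mono} follows from \eqref{energy}.

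Next take $h=\log(1+s\theta)$. We have $0\leq\int\rho h\leq s\int\rho\theta\leq Cs$, and
$$
-h_{\theta\theta}|\nabla\theta|^2=|\nabla h|^2,\qquad
\int\rho\theta^2h_\theta=s\int\frac{\rho\theta^2}{1+s\theta}\leq\int\rho\theta\leq C .
$$
Integrating \eqref{renorm} over $I$ gives \eqref{entropy}.
\end{proof}

\subsection{A parabolic estimate with linear loss}

Put $U=(G,\omega,\theta)$ and
$$
A(t)=R+\int\Bigl(\mu\omega^2+\frac{G^2}\nu+\rho\theta^2\Bigr),\qquad
X(t)=\frac12\int\bigl(\rho|\dot u|^2+K\kappa|\nabla\theta|^2\bigr).
$$
Notice that $A\geq R\geq3$, so that $\log A\geq1$.

\begin{prop}\label{p:parabolic}
There exist a $C^1$ function $Z$ and a continuous function $\cH>0$ on $[0,T]$ such that
\begin{gather}
\tfrac12X+RA^2\log A\leq Z\leq C\,(X+RA^2\log A),\label{Z1}\\
Z'+c\,\cH\leq C\,(RA\log A)\,Z,\label{Z2}\\
Z^2\leq CA\,\cH,\qquad\|U\|_{W^{1,4}}^2\leq CR^3\,\cH .\label{Z3}
\end{gather}
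\end{prop}

The proof takes four steps. The first two bound all the nonlinear terms by means of
$\|U\|_\infty$. In the third one we estimate this norm by cutting at a level $N\sim\log A$.
The last step builds $Z$. We shall use the notation $J=\det\nabla u$ and
$$
H=\int\Bigl(\dot\omega^2+\frac{\dot G^2}\nu+\rho\dot\theta^2\Bigr),\qquad
S=1+\|U\|_\infty+\sqrt{RX},\qquad W=S^2A .
$$

\subsubsection*{Step 1: bounds which are uniform in the bulk viscosity}

We start from the identities
\begin{equation}\label{dQF}
d=\frac{G+\theta p+p_e}\nu,\qquad Q=\nu d^2+\mu\omega^2-4\mu J,\qquad
F=(G+p_e)d+\mu\omega^2-4\mu J .
\end{equation}
By \eqref{H} and $\nu\geq2\mu$, we have $|d|\leq C(1+|U|)\leq CS$. Since $\int J=0$, we also
have
\begin{equation}\label{AQ}
c\|\nabla u\|_2^2\leq\int(\mu\omega^2+\nu d^2)=\int Q\leq CA,\qquad
A\leq CR+C\int(Q+\rho\theta^2).
\end{equation}
In particular $\int|Gd|\leq\|G/\sqrt\nu\|_2\|\sqrt\nu\,d\|_2\leq CA$. Using \eqref{divcurl},
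we deduce
\begin{equation}\label{FJ}
\|J\|_1+\|F\|_1\leq CA,\qquad\|\nabla u\|_4^4+\|F\|_2^2\leq CW .
\end{equation}

Now we take material derivatives. From $(\partial_t+u\cdot\nabla)\nabla u
=\nabla\dot u-(\nabla u)^2$ we obtain
\begin{equation}\label{kinematic}
\div\dot u=\dot d+d^2-2J,\qquad\curl\dot u=\dot\omega+\omega d,\qquad
\dot J+dJ=\operatorname{cof}(\nabla u):\nabla\dot u .
\end{equation}
As $\dot\rho=-\rho d$, the first identity of \eqref{dQF} gives
\begin{equation}\label{ddot}
\dot d=\frac{\dot G}\nu+\frac{p\,\dot\theta}\nu+\zeta d,\qquad
\zeta=-\rho\Bigl[\Bigl(\frac1\nu\Bigr)'G+\Bigl(\frac p\nu\Bigr)'\theta
+\Bigl(\frac{p_e}\nu\Bigr)'\Bigr],
\end{equation}
and $|\zeta|\leq CS$ by \eqref{H}. Recalling that $p^2/\nu\leq K\rho$, we infer
\begin{equation}\label{gradudot}
\int\nu\dot d^{\,2}+\|\nabla\dot u\|_2^2\leq C(H+W).
\end{equation}
Next,
$$
\dot F+dF=(\dot G-\rho p_e'd)\,d+(G+p_e)(\dot d+d^2)
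+\mu(2\omega\dot\omega+d\omega^2)-4\mu(\dot J+dJ).
$$
We pair $\dot G/\sqrt\nu$ with $\sqrt\nu\,d$, and $G/\sqrt\nu$ with $\sqrt\nu\,\dot d$. The
cubic terms are bounded in $L^1$ by $CSA=C\sqrt{AW}$. Therefore
\begin{equation}\label{Fdot}
\|\dot F+dF\|_1\leq C\sqrt{A(H+W)} .
\end{equation}
In the same way, from
$$
A'=\int\Bigl(2\mu\omega\dot\omega+\mu d\omega^2+\frac{2G\dot G}\nu
+\Bigl[\frac1\nu-\rho\Bigl(\frac1\nu\Bigr)'\Bigr]dG^2+2\rho\theta\dot\theta\Bigr)
$$
and $\int|d|G^2\leq S\int|Gd|\leq CSA$, we get
\begin{equation}\label{Adot}
|A'|\leq C\sqrt{A(H+W)} .
\end{equation}

It remains to record the elliptic bounds. By \eqref{elliptic}, Lemma \ref{l:mean},
\eqref{energy} and $\bar\omega=0$,
\begin{equation}\label{UH1}
\|\nabla U\|_2\leq C\sqrt{RX},\qquad|\bar U|\leq C\sqrt A+C\sqrt{RX}.
\end{equation}
Since $\int\rho\dot u=0$, Lemma \ref{l:mean} and Sobolev's inequality give
$\|\rho\dot u\|_4\leq CR^{3/2}\|\nabla\dot u\|_2$. We combine this with \eqref{elliptic},
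\eqref{gradudot} and the temperature equation, and find
\begin{equation}\label{UW14}
\|\Delta\theta\|_2^2\leq CR(H+W),\qquad\|\nabla U\|_4^2\leq CR^3(H+W).
\end{equation}

\subsubsection*{Step 2: energy estimates}

For any smooth $f$ one has
$$
(\partial_t+u\cdot\nabla+d)\,\partial_if
=\partial_i\dot f+\partial_i(df)-\sum_j\partial_j(f\,\partial_iu_j).
$$
The operator $\partial_t+u\cdot\nabla+d$ maps $\rho\dot u$ to $\rho\ddot u$. We apply it to
the momentum equation, multiply by $\dot u$ and integrate by parts:
$$
\frac12\ddt\int\rho|\dot u|^2+\int\dot G\div\dot u+\mu\int\dot\omega\curl\dot u
\leq CS\|\nabla u\|_2\|\nabla\dot u\|_2\leq C\sqrt{W(H+W)} .
$$
By \eqref{kinematic} and \eqref{ddot},
$$
\int\dot G\div\dot u=\int\frac{\dot G^2}\nu+\int\frac{p\,\dot\theta\dot G}\nu
+\int\dot G\,d\,(\zeta+d)-2\int\dot GJ .
$$
The second integral is at most $\frac12\int\dot G^2/\nu+\frac K2\int\rho\dot\theta^2$ in
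absolute value. The third one, as well as $\int\dot\omega\,\omega d$, is bounded by
$C\sqrt{HW}$. The last one has no factor $\nu$ to spare, so we write
$$
\int\dot GJ=\ddt\int GJ-\int G(\dot J+dJ),\qquad
\Bigl|\int G(\dot J+dJ)\Bigr|\leq CS\|\nabla u\|_2\|\nabla\dot u\|_2 .
$$
Altogether,
\begin{equation}\label{E1}
\ddt\int\Bigl(\frac\rho2|\dot u|^2-2GJ\Bigr)
+\int\Bigl(\mu\dot\omega^2+\frac{\dot G^2}{2\nu}\Bigr)
\leq\frac K2\int\rho\dot\theta^2+C\sqrt{W(H+W)} .
\end{equation}

Next we multiply the temperature equation by $\dot\theta$, which yields
$$
\ddt\int\Bigl(\frac\kappa2|\nabla\theta|^2-F\theta\Bigr)+\int\rho\dot\theta^2
\leq C\int|\nabla u||\nabla\theta|^2+\int\theta\,|\dot F+dF| .
$$
By Ladyzhenskaya's inequality and \eqref{UW14}, the first term on the right is at most
$$
C\sqrt A\,\|\nabla\theta\|_2\|\Delta\theta\|_2\leq C\sqrt{RAX(H+W)}\leq C\sqrt{W(H+W)} .
$$
The second term obeys the same bound by \eqref{Fdot}. We multiply this inequality by $K$,
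add it to \eqref{E1} and use Young's inequality. This gives
\begin{equation}\label{E2}
\widetilde X'+cH\leq CW,\qquad\text{where}\quad
\widetilde X=X-2\int GJ-K\int F\theta .
\end{equation}

We shall also need a lower bound for the dissipation. Testing the equations with $\dot u$
and $\theta$, we have
$$
\int\rho|\dot u|^2=-\int G\div\dot u-\mu\int\omega\curl\dot u,\qquad
\kappa\|\nabla\theta\|_2^2=\int F\theta-\int\rho\theta\dot\theta .
$$
Hence \eqref{FJ}, \eqref{kinematic} and \eqref{gradudot} imply
\begin{equation}\label{lower}
X\leq C\sqrt{A(H+W)} .
\end{equation}

\subsubsection*{Step 3: choice of the cutting level}

Apply \eqref{cut1} to $U$, and use \eqref{UH1}, \eqref{UW14} and $R\leq A$. For every
$N\geq1$,
$$
\sqrt W=S\sqrt A\leq CA+C\sqrt{NRAX}+C2^{-N/2}A^2\sqrt{H+W}.
$$
Given $\eps>0$, we can make $C2^{-N/2}A^2$ as small as we need with $N\leq C_\eps\log A$.
After absorbing the last occurrence of $W$, we obtain
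\begin{equation}\label{W}
W\leq\eps H+C_\eps\,(RA\log A)\,(X+A).
\end{equation}

The corrections in $\widetilde X$ have to be estimated without using $H$. By \eqref{dQF},
\eqref{divcurl} and \eqref{UH1},
$$
\|J\|_2+\|F\|_2\leq C(1+\|U\|_4^2)\leq C(A+RX),
$$
and $A+RX\leq(A+X)^2$. Thus \eqref{cut2} and \eqref{FJ} give
$$
|\widetilde X-X|\leq C\bigl(\sqrt A+\sqrt{NRX}\bigr)A+C2^{-N}(A+X)^3 .
$$
With $N=\lceil3\log_2(A+X)\rceil$, this becomes
$$
|\widetilde X-X|\leq\tfrac14X+C_0RA^2\log(A+X).
$$
By concavity, $\log(A+X)\leq\log(A+Y)+X/Y$ for all $Y>0$. Taking $Y=4C_0RA^2\leq4C_0A^3$, we
arrive at
\begin{equation}\label{corr}
|\widetilde X-X|\leq\tfrac12X+C_1RA^2\log A .
\end{equation}

\subsubsection*{Step 4: the functional $Z$}

Define
$$
Z=\widetilde X+(C_1+1)RA^2\log A,\qquad\cH=H+(RA\log A)\,Z .
$$
Then \eqref{Z1} follows from \eqref{corr}. In particular $X+A\leq CZ$, so \eqref{W} gives
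$H+W\leq C\cH$. By \eqref{Adot} and \eqref{Z1}, for any $\eps>0$,
$$
\bigl|(RA^2\log A)'\bigr|\leq CRA^{3/2}\log A\,\sqrt{H+W}
\leq\eps(H+W)+C_\eps\,(RA\log A)\,Z .
$$
We insert this in \eqref{E2}, and use \eqref{W} with $\eps$ small. The result is
$Z'+cH\leq C(RA\log A)Z$, which is equivalent to \eqref{Z2}.

Finally, \eqref{Z1} and \eqref{lower} yield
$$
Z^2\leq CA(H+W)+C(RA^2\log A)Z\leq CA\cH .
$$
The second inequality of \eqref{Z3} follows from \eqref{UW14} and $\|U\|_\infty^2\leq W$.
Proposition \ref{p:parabolic} is proved.

\subsection{Counting dyadic time scales}

Gronwall's lemma cannot be applied to \eqref{Z2}, since we have no bound for $A$ in
$L^1(0,T)$. We use \eqref{mono} instead.

\begin{prop}\label{p:count}
For all $t\in\,]0,T]$,
\begin{equation}\label{count}
\log Z(t)\leq e^{CR}\log(e+1/t).
\end{equation}
Moreover, with a constant $C'$ which depends on the initial datum but not on $T$ or $R$,
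\begin{equation}\label{global-bound}
\sup_{[0,T]}Z+\int_0^T\cH\dd t\leq(1+T)\exp\bigl(e^{C'R}\bigr).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a lifetime function.} Recall that $Z\geq A\geq R\geq3$, and set
$$
y=(RZ\log Z)^{-1/2}.
$$
Then $y'=-\frac12\bigl(1+\frac1{\log Z}\bigr)yZ'/Z$, where the factor
$\frac12(1+\frac1{\log Z})$ lies in $[\frac12,1]$. By \eqref{Z1},
$$
(y\,RA\log A)^2=\frac{RA^2\log A}{Z}\cdot\frac{\log A}{\log Z}\leq1 .
$$
Therefore \eqref{Z2} implies
\begin{equation}\label{y}
y'+C_2\geq c\,\frac{y\cH}Z\geq0 .
\end{equation}

Fix $t_*\in\,]0,T]$, and let $m$ be the corresponding function of Proposition \ref{p:mono}.
Consider $s>0$ such that
\begin{equation}\label{s}
y(t_*)\leq s\leq t_*/2,\qquad L:=\log(1/s)\geq C_3R,
\end{equation}
where $C_3\geq1$ will be chosen large. Put $I=[t_*-2s,t_*-s]$. We claim that
\begin{equation}\label{claim}
\int_Im(t)\dd t\geq\frac{c}{RL}.
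\end{equation}

\smallbreak
\emph{Step 2: the size of the solution at most times of $I$.} Integrating \eqref{y} up to
$t_*$, we find that $y\leq Cs$ on $I$ and $\int_Iy\cH/Z\dd t\leq Cs$. Let
$f=\log(1+s\theta)$. By \eqref{entropy} and Chebyshev's inequality, there is a set
$I'\subset I$ of measure at least $s/2$ on which
\begin{equation}\label{good}
\frac{y\cH}Z+\|\nabla f\|_2^2+s\int\frac{Q+\rho\theta^2}{1+s\theta}\leq C .
\end{equation}
Fix a time $t\in I'$. From \eqref{Z3} and \eqref{good} we get
\begin{equation}\label{yZ}
yZ\leq CA .
\end{equation}
This means that $Z/\log Z\leq CRA^2\leq CA^3$, whence $Z\leq CA^6$. Furthermore
$\|\nabla\theta\|_4^2\leq CR^3Z/y\leq CZ^6$. So we can choose an integer $N\geq1$ with
\begin{equation}\label{N}
N\leq C\log A,\qquad2^{-N/2}\|\nabla\theta\|_4\leq1 .
\end{equation}

Let $g$ be any smooth function such that $0\leq g\leq s\theta$ and
$|\nabla g|\leq s|\nabla\theta|$. By \eqref{cut1}, Lemma \ref{l:mean}, \eqref{energy} and
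\eqref{N},
\begin{equation}\label{g}
\|g\|_\infty\leq Cs+C\sqrt{R\log A}\,\|\nabla g\|_2 .
\end{equation}
The choice $g=f$ gives $\|f\|_\infty\leq C\sqrt{R\log A}$. On the other hand, by \eqref{AQ}
and \eqref{good},
$$
A\leq CR+Cs^{-1}e^{\|f\|_\infty}.
$$
Since $R\leq L\leq1/s$, it follows that $\log A\leq C+L+C\sqrt{R\log A}$. Hence
\begin{equation}\label{logA}
\log A\leq CL,\qquad\log Z\leq CL .
\end{equation}
Returning to \eqref{yZ}, and using $y\leq Cs$, we also get the lower bound
\begin{equation}\label{Alower}
A\geq c\,yZ=\frac c{Ry\log Z}\geq\frac c{RsL}.
\end{equation}

\smallbreak
\emph{Step 3: proof of the claim.} We still work at a time $t\in I'$, so that
$s\leq t_*-t\leq2s$. There are two cases.

Suppose first that $\|\theta(t)\|_\infty\leq1/s$. Then, by \eqref{AQ},
$$
m(t)\geq\frac19\int(Q+\rho\theta^2)\geq cA-CR .
$$
We have $R\cdot RsL\leq L^3e^{-L}$, which is as small as we wish if $C_3$ is large. So
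\eqref{Alower} gives $m(t)\geq c/(RsL)$.

Suppose now that $\|\theta(t)\|_\infty>1/s$. We apply \eqref{g} to
$g=1-(1+s\theta)^{-1/2}$, for which
$$
\|g\|_\infty>\frac14,\qquad
\|\nabla g\|_2^2=\frac{s^2}4\int\frac{|\nabla\theta|^2}{(1+s\theta)^3}\leq2s\,m(t).
$$
In view of \eqref{logA}, we obtain $1/4\leq Cs+C\sqrt{RLs\,m(t)}$. If $C_3$ is large, then
$Cs\leq1/8$, and again $m(t)\geq c/(RsL)$.

Integrating over $I'$ proves \eqref{claim}.

\smallbreak
\emph{Step 4: summation.} Let $j_0$ be the least integer such that $2^{-j_0}\leq t_*/2$ and
$j_0\log2\geq C_3R$. Then $j_0\leq CR\log(e+1/t_*)$. Let $j_1$ be the largest integer such
that $2^{-j_1}\geq y(t_*)$. If $j_1\geq j_0$, condition \eqref{s} holds for $s=2^{-j}$
whenever $j_0\leq j\leq j_1$, and the corresponding intervals do not overlap. By \eqref{mono}
and \eqref{claim},
$$
\log\frac{j_1+1}{j_0}\leq\sum_{j=j_0}^{j_1}\frac1j\leq CR .
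$$
Thus $j_1+1\leq j_0e^{CR}$, and this is also true when $j_1<j_0$. As
$Z(t_*)\leq y(t_*)^{-2}\leq4^{j_1+1}$, estimate \eqref{count} follows.

It remains to treat small times. We have $Z(0)\leq C'R^4$, so $y(0)\geq1/(C'R^3)$. By
\eqref{y}, $y(t)\geq y(0)/2$ as long as $t\leq t_0:=y(0)/(2C_2)$, and then $Z(t)\leq C'R^6$.
For $t\geq t_0$ we use \eqref{count}. In both cases $\log Z(t)\leq e^{C'R}$. Finally, the
right-hand side of \eqref{Z2} is at most $CZ^2$, so an integration in time gives
\eqref{global-bound}.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

We first prove Theorem \ref{t:global}, and then turn to the sharpness statement.

\subsection{Proof of global existence}

Consider the maximal solution of Proposition \ref{p:local}, and assume by contradiction that
$T^*<+\infty$. In Steps 1 to 3, the constants may depend on the initial datum and on $T^*$.

\subsubsection*{Step 1: pointwise bounds for the density and the temperature}

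For $T<T^*$, let $\rho_T$ be the maximum of $\rho$ on $[0,T]\times\T^2$, and apply
Section \ref{s:estimates} with $R=3+\rho_T$. Since $\theta p\geq0$, the first equation of
\eqref{system} gives $(\partial_t+u\cdot\nabla)\Theta(\rho)\leq|G|+K$. We integrate along the
trajectories of $u$, and use \eqref{Z3} and \eqref{global-bound}:
$$
\Theta(\rho_T)\leq\Theta(\max\rho_0)+KT+\int_0^T\|G\|_\infty\dd t
\leq\exp\bigl(e^{C(3+\rho_T)}\bigr).
$$
By \eqref{growth}, this prevents $\rho_T$ from tending to $\rho^*$ as $T\to T^*$.

We may therefore use a single value of $R$ for all $T<T^*$. Then \eqref{global-bound},
\eqref{UH1} and \eqref{Z3} show that
\begin{equation}\label{Sigma}
U\in L^\infty(0,T^*;H^1),\qquad\Sigma:=1+\|U\|_{W^{1,4}}\in L^2(0,T^*).
\end{equation}
As $\|d\|_\infty\leq C\Sigma$, the continuity equation bounds $\rho$ from below by a positive
constant. So $\rho$ stays in a compact subset of $]0,\rho^*[$. Finally, the minimum principle
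applied to \eqref{super} gives
$$
\theta(t,x)\geq\bigl(Kt+1/\min\theta_0\bigr)^{-1}.
$$

\subsubsection*{Step 2: the Lipschitz bound for the velocity}

Let $V(t)=\int_0^t\|\nabla u\|_\infty$. By the first identity of \eqref{dQF},
$$
\|\nabla d\|_4\leq C\Sigma\,(1+\|\nabla\rho\|_4).
$$
Differentiating the continuity equation, we get
$$
\ddt\|\nabla\rho\|_4\leq C\|\nabla u\|_\infty\|\nabla\rho\|_4+C\|\nabla d\|_4 .
$$
Hence $1+\|\nabla\rho\|_4\leq Ce^{CV}$ and $\|\nabla d\|_4\leq C\Sigma e^{CV}$.

As in \cite{FL}, and in the spirit of \cite{BKM}, we turn this exponential bound into a
linear one. We apply \eqref{cut3} with $N$ equal to a large multiple of $1+V$, rounded up to
an integer. Together with \eqref{divcurl}, this yields
$$
V'=\|\nabla u\|_\infty\leq C\|(d,\omega)\|_{B^0_{\infty,1}}\leq C\Sigma\,(1+V).
$$
By Gronwall's lemma, $V$ is bounded, and so is $\|\nabla\rho\|_4$. Going back to \eqref{dQF},
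\eqref{divcurl} and \eqref{Sigma}, and using \eqref{energy} for the mean of $u$, we obtain
\begin{equation}\label{reg}
\rho\in L^\infty(0,T^*;W^{1,4}),\qquad
u\in L^\infty(0,T^*;H^2)\cap L^2(0,T^*;W^{2,4}).
\end{equation}

\subsubsection*{Step 3: higher regularity}

By \eqref{reg}, $\partial_t\rho\in L^\infty(0,T^*;L^4)$. Thus $\rho$ belongs to
$W^{1,4}(]0,T^*[\,\times\T^2)$, and it is uniformly H\"older continuous in $(t,x)$. The
temperature solves
$$
\partial_t\theta+u\cdot\nabla\theta-\frac\kappa\rho\Delta\theta=\frac F\rho,
$$
where $u$ is bounded and $F\in L^\infty(0,T^*;L^8)$. For a uniformly parabolic equation with
continuous leading coefficient, bounded drift and smooth initial datum, a right-hand side in
$L^8$ gives $\partial_t\theta,\nabla^2\theta\in L^8$ (see \cite{LSU}, Chapter IV, Section 9).
By parabolic embedding, $\theta$ and $\nabla\theta$ are bounded. So $w=(u,\theta)$ satisfies
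$$
w\in L^\infty(0,T^*;W^{1,8})\cap L^2(0,T^*;W^{2,4}).
$$

Write the last two equations of \eqref{NSF} as $\partial_tw-\mathcal A(\rho)\nabla^2w=\Phi$,
where
$$
\mathcal A(\rho)\nabla^2w=\rho^{-1}\bigl(\mu\Delta u+(\mu+\lambda)\nabla\div u,\
\kappa\Delta\theta\bigr).
$$
With $b$ standing for smooth functions, $\Phi$ is a sum of terms of two kinds. The first kind
is $g\nabla b(\rho)$, with $g\in\{1,\theta,d\}$. The second kind is $b(\rho)g$, with $g$ of
the form $\nabla\theta$, $w\nabla w$ or $\nabla u\nabla u$; such $g$ are bounded in $L^4$.

Fix $k\geq3$, and set $Y=1+\|(\rho,w)\|_{H^k}^2$ and $\Gamma=1+\|w\|_{W^{2,4}}$. We use
\eqref{moser}, \eqref{reg} and $\|b(\rho)\|_{W^{k-1,4}}\leq C\|b(\rho)\|_{H^k}\leq C\sqrt Y$.
For $|\alpha|\leq k-1$, they give
$$
\|\partial^\alpha\Phi\|_2+\|[\partial^\alpha,\mathcal A(\rho)]\nabla^2w\|_2
\leq C\|w\|_{W^{k,4}}+C\Gamma\sqrt Y .
$$
For $v=\partial^\alpha w$, two integrations by parts show that
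$$
\int\mathcal A(\rho)\nabla^2v\cdot\Delta v
\geq c\|\nabla^2v\|_2^2-C\|\nabla\rho\|_4\|\nabla v\|_4\|\nabla^2v\|_2 .
$$
Likewise, the continuity equation and \eqref{moser} give
$$
\ddt\|\rho\|_{H^k}\leq C\Gamma\|\rho\|_{H^k}+C\|u\|_{H^{k+1}} .
$$
We test the equation for $v$ with $v-\Delta v$, sum over $\alpha$, and use
$\|w\|_{W^{k,4}}^2\leq C\|w\|_{H^k}\|w\|_{H^{k+1}}$. The result is
$$
Y'+c\|w\|_{H^{k+1}}^2\leq C\,\Gamma^2Y .
$$
Since $\Gamma\in L^2(0,T^*)$, every $H^k$ norm of the solution is bounded on $[0,T^*[$. With
Step 1, this contradicts Proposition \ref{p:local}. Hence $T^*=+\infty$.

\medbreak
If $\rho^*<+\infty$, we can take $R=3+\rho^*$ for all times. Then \eqref{universal} follows
from \eqref{count}, \eqref{Z1}, \eqref{AQ} and \eqref{UH1}. The proof of
Theorem \ref{t:global} is complete.

\subsection{Breakdown for integrable bulk viscosities}

We now prove Theorem \ref{t:sharp}. The idea is that an integrable viscosity cannot stop the
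gas before it has used up its free volume. Below, $\delta\leq1/2$ and the constants do not
depend on $\delta$.

By uniqueness, the solution is invariant under translations and reflections in $x_2$. So it
depends only on $(t,x_1)$, and $u_2=\omega=0$. Let $\chi(t,\xi)$ be the flow of $u_1$, with
$\chi(0,\xi)=\xi$, and regard $\rho$, $\theta$ and $P$ as functions of $(t,\xi)$. Then
\eqref{system} gives
\begin{equation}\label{lagrange}
\rho\,\partial_\xi\chi=\rho_0,\qquad
\rho_0\,\partial_t^2\chi=-\partial_\xi\bigl(\partial_t\Theta(\rho)+P\bigr).
\end{equation}
Since $\rho<\rho^*$, we have $\partial_\xi\chi>1-\delta$. As $\partial_\xi\chi$ has mean $1$,
it follows that
\begin{equation}\label{free}
\int_0^1|\partial_\xi\chi-1|\dd\xi\leq2\delta,\qquad
\int_0^1\Bigl(\frac{\rho^*}\rho-1\Bigr)\dd\xi=\frac\delta{1-\delta}.
\end{equation}

The integrability of $\lambda$ allows us to normalize $\Theta$ by $\Theta(\rho^*)=0$. Near
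$\rho=0$, the function $|\Theta|$ grows only logarithmically. Hence, for every $\eps>0$,
$$
|\Theta(\rho)|\leq\eps+C_\eps\,(\rho^*/\rho-1).
$$
By \eqref{free}, $\int_0^1|\Theta(\rho)|\dd\xi\leq\eta(\delta)$ for all $t<T^*$, where
$\eta(\delta)\to0$ as $\delta\to0$. Moreover, the conservation of energy gives
$\int_0^1P\dd\xi\leq\mathsf r\rho^*\int_0^1\theta\dd\xi\leq C$.

Let $\Psi(t)=\int_0^1\partial_t\chi\,\sin(2\pi\xi)\dd\xi$, so that $\Psi(0)=1/2$. Testing the
second equation of \eqref{lagrange} with $\sin(2\pi\xi)$ and integrating in time, we get
$$
|\Psi(t)-1/2|\leq C\bigl(\eta(\delta)+t\bigr).
$$
Suppose that $T^*>2\delta$. If $\delta$ is small, then $\Psi\geq1/4$ on $[0,2\delta]$.
Therefore, by \eqref{free},
$$
\frac\delta2\leq\int_0^{2\delta}\Psi\dd t
=\frac1{2\pi}\int_0^1\bigl(\partial_\xi\chi(2\delta,\xi)-1\bigr)\cos(2\pi\xi)\dd\xi
\leq\frac\delta\pi,
$$
which is impossible. This proves Theorem \ref{t:sharp}.

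\end{document}
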